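# Oscillatory motions of the three-body problem have full Hausdorff dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any three positive masses, in the plane and in space, the initial conditions that are oscillatory in both time directions form a set of full Hausdorff dimension. This holds in phase space and in every negative energy level. The same is true for complete capture and for the other mixed combinations of bounded, oscillatory and hyperbolic-elliptic final motions.

## 1. Introduction

Consider three Newtonian point masses $m_0,m_1,m_2>0$ with centre of mass fixed at the origin. The phase space has dimension $D=8$ in the planar problem and $D=12$ in the spatial one. Let $H$ be the energy and $J$ the length of the angular momentum. Following Chazy, as time tends to $\pm\infty$ a solution is

- *bounded* ($B^\pm$) if the diameter of the configuration stays bounded;
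- *oscillatory* ($OS^\pm$) if the diameter has infinite upper limit and finite lower limit;
- *hyperbolic-elliptic* ($HE^\pm$) if one body, here $m_2$, escapes with positive limiting speed while the other two stay at bounded distance.

**Previous results.** Oscillatory motions were first constructed by Sitnikov [S] and Alekseev (see [A]) in a symmetric subsystem. Moser [Mo] explained them through orbits homoclinic to infinity. In the restricted planar circular problem they exist for all mass ratios [GMS], and for small mass ratios they can accumulate on a collision [GLS]. In the unrestricted planar problem they were obtained by Moeckel [Moe] for an open set of masses, and by Guardia, Martín, Paradela and Seara [GMPS] whenever the masses are not all equal. Guardia and Paradela [GP] found oscillatory orbits whose binary visits a locally dense set of ellipses.

The central question, recalled in [GLS], is how large the set $OS^-\cap OS^+$ is. The Kolmogorov–Alekseev conjecture says that it has measure zero. Gorodetski and Kaloshin [GK] proved that it has full Hausdorff dimension in two *restricted* problems, the Sitnikov problem and the planar circular problem, for Baire-generic parameters in certain open sets. See also [GMP]. These proofs use homoclinic tangencies of surface maps. I know of no corresponding result for the unrestricted problem, for any masses.

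**Theorem.** *Let $m_0,m_1,m_2>0$ be arbitrary, and consider the planar or the spatial problem. Let $\mathcal C_1,\mathcal C_2\in\{HE,B,OS\}$, not both $HE$.*

1. *For every $\delta>0$ there is $C$ such that, whenever $H<0$ and $J^2|H|\ge C$, the set $\mathcal C_1^-\cap\mathcal C_2^+$ has Hausdorff dimension at least $D-2-\delta$ in the level set of $(H,J)$.*
2. *The set $\mathcal C_1^-\cap\mathcal C_2^+$ has Hausdorff dimension $D-1$ in every negative energy level, and $D$ in phase space.*

In particular, $OS^-\cap OS^+$ has dimension $8$ in the plane and $12$ in space. The theorem also covers $HE^-\cap B^+$ (complete capture), $HE^-\cap OS^+$ and $B^-\cap OS^+$, which are known to have measure zero [A]. It does not decide the measure of $OS^-\cap OS^+$, and it does not give the exact dimension at fixed $(H,J)$.

**Method.** A distant, nearly parabolic passage of $m_2$ changes the energy of the binary by an exponentially small amount, of order $\varepsilon$. If the outer energy is kept slightly smaller than $\varepsilon$, both the number of available return times and the Lipschitz constant of the return map are roughly $\varepsilon^{-3/2}$. This gives almost full dimension in two directions, without tangencies.

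The main difficulty lies in the other directions, the eccentricity and inclination of the binary, which may drift. There are two kinds of passage, and they give these variables opposite kicks. We show that choosing between the two confines the drift forever, for an open set of initial values and for every sequence of return times.

The complex-time analysis in Section 4 follows ideas of Lazutkin [L] and of [GMS]. Pairs of scattering maps at infinity were used in [GPS, GP], and control by several scattering maps appears in [P]. Inserting long excursions sparsely, to preserve dimension, is an idea used in [GK]. No theorem from these papers is needed below.

**Conventions.** $G$ is a large parameter, and $o(1)$ refers to $G\to\infty$. We write $O^*(x)$ for $O(G^Cx)$ with some constant $C$. Complex domains are shrunk by a fixed factor whenever Cauchy estimates are used. We set
$$b=G^3/3,\qquad \varepsilon=e^{-b}.$$

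## 2. Coordinates

Let $x$ be the vector from $m_0$ to $m_1$, and $y$ the vector from their centre of mass to $m_2$. Put $r=|y|$, $p=\dot r$, $\Gamma=|y\times\dot y|$ and $\mu_j=m_j/(m_0+m_1)$.

Fix $H<0$. Choose units in which the outer Kepler energy is
$$E=\frac{p^2}2+\frac{\Gamma^2}{2r^2}-\frac1r,$$
and in which the inner Kepler motion of energy $H$ has frequency $1$. Its Delaunay action $L_0$ and semimajor axis $a_0$ then depend only on the mass ratios. In these units $J$ is a constant multiple of the original $J|H|^{1/2}$. Put $G=J-L_0$.

Write the inner Delaunay action as $L=L_0+I$. The energy relation is
$$h(I)+E+V=0,\qquad h(I)=I+O(I^2),\tag{2.1}$$
where
$$V=\frac1{|y|}-\frac{\mu_0}{|y+\mu_1x|}-\frac{\mu_1}{|y-\mu_0x|}
=-\sum_{n\ge2}c_n\frac{|x|^n}{r^{n+1}}\mathsf P_n(\cos\angle(x,y)).$$
Here $\mathsf P_n$ are the Legendre polynomials and $c_n=\mu_1\mu_0^n+\mu_0(-\mu_1)^n$. For all masses, $c_2,c_4>0$.

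Take a frame with third axis along $y\times\dot y$. We consider inner ellipses that are nearly circular, nearly horizontal and prograde. Let $\lambda$ be the inner mean longitude and $\Gamma_1$ the inner angular momentum. Define $z=(\xi,\zeta)\in\mathbb C^2$ by
$$|\xi|^2=L-\Gamma_1,\qquad |\zeta|^2=\Gamma_1+\Gamma-J,$$
with $\arg\xi$ the longitude of pericentre and $\arg\zeta$ the longitude of the ascending node. Then $\Gamma=G-I+|z|^2$. For the planar problem, delete $\zeta$ throughout the paper.

Jacobi's reduction of the nodes gives the one-form $L\,dl+\Gamma_1dg_1+\Gamma\,dg_2+p\,dr$. Here $l$ is the inner mean anomaly, and $g_1,g_2$ are the angles from the respective ascending nodes on the invariable plane to the inner pericentre and to $y$. If the first axis points along $y$, then $\arg\zeta=\pi-g_2$, $\arg\xi=\arg\zeta+g_1$ and $\lambda=\arg\xi+l$. The reduced symplectic form is therefore $\Omega+dp\wedge dr$, where
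$$\Omega=dI\wedge d\lambda+\omega,\qquad \omega=-\sum_jd|z_j|^2\wedge d\arg z_j .$$
If instead the first axis points to the osculating outer pericentre, the form is $\Omega+dE\wedge dt$, where $t$ is the Kepler time since that pericentre. Hamiltonian vector fields in $z$ are defined by $\omega(\mathcal X_W,\cdot)=dW$.

Let $X\in\mathbb C$ be the inner position in its own plane, with argument the true longitude. Put $x_\pm=x_1\pm ix_2$. Then
$$x_+=(1-|\iota|^2)X+\iota^2\bar X,\qquad x_3=2\sqrt{1-|\iota|^2}\,\operatorname{Im}(\bar\iota X),\qquad
\iota=\zeta\Big(\frac{2J+|\zeta|^2}{4\Gamma_1\Gamma}\Big)^{1/2}.$$

From now on $z$ and $\bar z$ are independent complex variables, and a bound on $z$ includes $\bar z$ unless they are distinguished. The functions $x_\pm,x_3$ are holomorphic and bounded, uniformly in $G$, for $|\operatorname{Im}\lambda|\le2$ and $|I|,|z|\le c_0$. They extend by rotational equivariance:
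$$(e^{i\lambda},z,\bar z)\mapsto(ke^{i\lambda},kz,k^{-1}\bar z)\quad\text{gives}\quad(x_+,x_-,x_3)\mapsto(kx_+,k^{-1}x_-,x_3).\tag{2.2}$$

Let $x_\infty(\lambda,z)$ be the limit of $x_+$ as $G\to\infty$, at $I=0$ and $\bar z=0$. Let $\Phi_n(z)$ be the coefficient of $e^{i\lambda}$ in $x_\infty^n$, and put
$$\Phi=\sqrt{2\pi}\sum_{n\ge2}\frac{c_n}{n!}\Phi_n .$$

**Lemma 1.** *$\Phi(0)=0$, the linear part of $\Phi$ is a nonzero multiple of $\xi$, and the coefficients of $\xi^3$ and $\xi\zeta^2$ are nonzero.*

*Proof.* By (2.2), $\Phi_n$ is homogeneous of degree $n-1$. Let $F$ be the eccentric longitude and $u=(2L_0)^{-1/2}\xi e^{-iF}$. At $\bar z=0$, Kepler's equation becomes $ue^{-u}=w:=(2L_0)^{-1/2}\xi e^{-i\lambda}$, and
$$X=a_0e^{i\lambda}e^{-u}(1-u)^2,\qquad \bar X=a_0e^{-i\lambda}e^u,\qquad x_\infty=X+\frac{\zeta^2}{2L_0}\bar X.$$
Lagrange inversion gives $[w^k]f(u)=[u^k]f(u)(1-u)e^{ku}$. The coefficients of $\xi$, $\xi^3$ and $\xi\zeta^2$ come from $X^2$, $X^4$ and $X^3\bar X$. They are positive multiples of
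$$[u]\,e^{-u}(1-u)^5=-6,\qquad [u^3]\,e^{-u}(1-u)^9=-\tfrac{374}3,\qquad [u]\,e^{-u}(1-u)^7=-8.\qquad\square$$

## 3. From pericentre to apocentre

In this section we use the pericentre frame. For $-G^{-3}\le E\le0$ let $t_*(E)=\pi(-2E)^{-3/2}\in(0,\infty]$ be the half-period, and put $T=G^3+|t|$.

The Kepler solution $y(t,E,\Gamma)$ is analytic wherever $y\neq0$, including at $E=0$ and at $\Gamma=0$. Indeed, $y=u^2$, where $u''=Eu/2$, $dt=|u|^2ds$, $u(0)=\Gamma/k$, $u'(0)=ik/2$ and $k^2=1+\sqrt{1+2E\Gamma^2}$. Moreover,
$$y(t,E,\Gamma)=T^{2/3}\,y(t/T,\;T^{2/3}E,\;T^{-1/3}\Gamma).$$
For $|t|\le t_*(E)$ and $\Gamma=G$, the rescaled arguments lie in a fixed compact set on which $y\ne0$. Hence $V=O(T^{-2})$, and this persists under complex changes of $t$ by $c_0T$ and of $E$ by $c_0T^{-2/3}$, after decreasing $c_0$.

Eliminate $I$ by (2.1) and use $t$ as time; note that $\dot t=1+V_E$. With $n(E)=h'(h^{-1}(-E))$, we obtain on this domain
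$$\frac{dE}{dt}=O(T^{-3}),\qquad \frac{dz}{dt}=O(T^{-2}),\qquad \frac{d\lambda}{dt}=n(E)+O(T^{-4/3}).\tag{3.1}$$
The $O$-terms keep their bounds under differentiation in $\lambda,z$, and lose a factor $T^{2/3}$ under differentiation in $E$.

**Lemma 2.** *Given $\lambda$, small $z$ and $E\in[-G^{-3},0]$, there is a unique solution in this domain on $0\le\pm t\le t_*(E)$ with phase $\lambda$ at $t=0$ and values $(E,z)$ at $t=\pm t_*$ (as limits if $E=0$).*

*Let $(I^\pm,z^\pm)(\lambda,E,z)$ be its values at $t=0$. For $E<0$, let $\lambda\pm t_*+\Theta^\pm(\lambda,E,z)$ be its final phase. These functions are holomorphic in $(\lambda,z)$ on a fixed domain and $C^1$ for $E<0$, and $I^\pm,z^\pm$ are continuous at $E=0$. With $\ell=\log(1/|E|)$,*
$$I^\pm=h^{-1}(-E)+O(G^{-6}),\qquad z^\pm=z+O(G^{-3}),\qquad \partial_{\lambda,z}\Theta^\pm=O(G^{-1}),$$
$$\partial_EI^\pm=-1+O\big(G^{-4}(G^2+\ell)\big),\qquad \partial_Ez^\pm=O(G^2+\ell),\qquad \partial_E\Theta^\pm=O(|E|^{-3/2}).$$

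*Proof.* Take the sign $+$, and write the solution as $E+e(t)$, $z+w(t)$, $\lambda+n(E)t+\vartheta(t)$. Integrate the equations for $e,w$ from $t_*$, and the equation for $\vartheta$ from $0$. Consider a small fixed ball for the norm $\sup\max(T^{3/2}|e|,|w|,|\vartheta|)$. By (3.1), the resulting operator has size and Lipschitz constant $O(1/G)$ on this ball.

Every solution in the domain with these boundary values satisfies
$$e=O(T^{-2}),\qquad w=O(T^{-1}),\qquad \vartheta=O(G^{-1}),\tag{3.2}$$
so it lies in the ball. This proves existence, uniqueness and the first line of estimates. Continuity at $E=0$ follows from dominated convergence in the integral equations.

Now differentiate these equations in $E<0$, and divide the weights in the norm by $\Lambda=T+G\ell$. The linear part still has norm $O(1/G)$, because
$$\int_t^{t_*}T^{-3}\Lambda\lesssim T^{-2}\Lambda,\qquad \int_0^{t_*}T^{-2}\Lambda\lesssim\ell,\qquad \int_0^tT^{-4/3}\Lambda\lesssim\Lambda/G.$$
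The inhomogeneous terms come from $E$ itself, from the phase $n(E)t$ and from the endpoint $t_*$. In the equations for $e,w,\vartheta$ they are $O(T^{-1})$, $O(\ell)$ and $O(T^{2/3})$. So the derivative has norm $O(1/G)$. Evaluating at $0$ and at $t_*$, and using (2.1), gives the second line. $\square$

Let $j^\pm(\lambda,z)=(\lambda,I^\pm,z^\pm)|_{E=0}$. These maps parametrize the parabolic orbits in the pericentre section. The flow between sections $t=\text{const}$ preserves $\Omega$ and the actions of loops. Letting $t\to\pm\infty$ in (3.2), with Cauchy estimates, gives
$$(j^\pm)^*\Omega=\omega,\qquad \int_0^{2\pi}\Big(I^\pm+\tfrac12\omega(z^\pm,\partial_\lambda z^\pm)\Big)d\lambda=0.\tag{3.3}$$
We compare the two families through the functions $Z$ and $\mathcal D$ defined by
$$z^+(\lambda,0,Z(\lambda,z))=z^-(\lambda,0,z),\qquad \mathcal D(\lambda,z)=I^-(\lambda,0,z)-I^+(\lambda,0,Z(\lambda,z)).\tag{3.4}$$

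**Lemma 3.** *At $E=0$ we have $\partial_\lambda z^\pm=O(G^{-6})$. For $|z|\le1/G$,*
$$Z_j(\lambda,z)=e^{i\alpha_j}z_j+k_j+O(G^{-6}),$$
*where the $k_j=O(G^{-5})$ are constants and*
$$(\alpha_1,\alpha_2)=\frac{3\pi c_2a_0^2}{2L_0G^3}\Big(1-\frac{L_0}G,\;-1-\frac{2L_0}G\Big).$$

*Proof.* By (3.2), $dz/dt=-iV_{\bar z}+O(T^{-3})$, where $V$ is evaluated at $I=E=0$, at the limiting value of $z$, and at the actual phase. Let $\langle\cdot\rangle$ denote the mean in $\lambda$. One integration by parts shows that $V-\langle V\rangle$ contributes $O(G^{-6})$ on each half-line. This gives the first claim, and also
$$Z=z-i\partial_{\bar z}\mathcal K+O(G^{-6}),\qquad \mathcal K=\int_{\mathbb R}\langle V\rangle\,dt.$$
The multipoles with $n\geq3$ contribute $O(G^{-5})$ to $\mathcal K$ on a fixed polydisc. For the quadrupole, use the true anomaly $f$, with $dt=r^2df/\Gamma$ and $1/r=(1+\cos f)/\Gamma^2$. Its contribution is
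$$-\frac{\pi c_2}{2\Gamma^3}\big\langle|x|^2-3x_3^2\big\rangle
=-\frac{\pi c_2a_0^2}{2(G+|z|^2)^3}\Big(1+\frac{3|\xi|^2}{L_0}-\frac{3J|\zeta|^2}{GL_0}+O(|z|^4)\Big).$$
Differentiating gives the result. $\square$

In particular, for each fixed nonzero integer vector $k$ and all large $G$,
$$|e^{ik\cdot\alpha}-1|\gtrsim G^{-4}.\tag{3.5}$$

## 4. The exponentially small part of a passage

**Proposition 4.** *There is $c'>0$ such that the following holds for large $G$, on $|z|\le c'/G$, $|\operatorname{Im}\lambda|\le c'$. There exist a symplectic map $S$ and functions*
$$\psi(\lambda,z)=\lambda+o(1),\qquad W(\lambda,z)=W_1(z)e^{i\psi}+W_{-1}(z)e^{-i\psi},$$
*with $S,\psi,W$ holomorphic and real at real points and $\psi-\lambda$ periodic, such that*
$$Z(\lambda,z)=Sz+\mathcal X_{W(\lambda,\cdot)}(Sz)+O^*(\varepsilon^{3/2}),\qquad
\mathcal D(\lambda,z)=\partial_\lambda W(\lambda,Sz)+O^*(\varepsilon^{3/2}),\tag{4.1}$$
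$$W_1(z)=\varepsilon G^{1/2}\big(\chi(G^2z\cdot\bar z)\,\Phi(Gz)+o(1)\big).\tag{4.2}$$
*Here $\chi$ is holomorphic and bounded uniformly in $G$, and $\chi(0)=1$.*

### Step 1. A complex time

The reference parabola is
$$\tau=\tfrac12G^3(\sigma+\sigma^3/3),\qquad r_0=\tfrac12G^2(1+\sigma^2),\qquad p_0=\frac{G\sigma}{r_0},\qquad q=e^{if_0}=\frac{1+i\sigma}{1-i\sigma}.$$
The function $\sigma=2\sinh(\frac13\operatorname{arsinh}(\tau/b))$ is holomorphic off the cuts $\pm i[b,\infty)$. Its values satisfy $(\operatorname{Im}\sigma)^2<1+(\operatorname{Re}\sigma)^2/3$, so $|2+\sigma^2|\asymp1+|\sigma|^2$. We work on
$$\Sigma^\pm=\{is+\tau':\ |s|\le b-1,\ |\operatorname{Im}\tau'|\le\pm\operatorname{Re}\tau'\}.$$
These sets meet in a vertical segment $\Sigma^0$. Put
$$d=\min_\pm|\tau\pm ib|,\qquad \kappa=\frac{|r_0|^2}{G^2(1+|\sigma|^2)},\qquad g=\frac{G^{3/4}}{|r_0|^2},\qquad v=\frac1{|r_0|d^2}+\frac1{|r_0|^3}.$$
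Everything below is symmetric under complex conjugation, so it suffices to check estimates for $\operatorname{Im}\tau\ge0$. There $\kappa\asymp|r_0q|$, and the identity $\tau-ib=G^3(\sigma-i)^2(\sigma+2i)/6$ gives the following orders of magnitude.

| | $\lvert r_0\rvert$ | $\lvert q\rvert$ | $\kappa$ | $g$ |
|---|---|---|---|---|
| $d\le G^3$ | $(Gd)^{1/2}$ | $(d/G^3)^{1/2}$ | $d/G$ | $G^{-1/4}d^{-1}$ |
| $d\ge G^3$ | $d^{2/3}$ | $1$ | $d^{2/3}$ | $G^{3/4}d^{-4/3}$ |

Also $|p_0/r_0|+G/|r_0|^2\lesssim1/d$.

Fix small constants $c\ll\varrho\ll1$. Let $m(\tau)$ be $|q|$ truncated to the interval $[\varrho/G,\,G/\varrho]$, and put
$$\rho_0=G^{-1/4}d^{-5/3},\qquad \rho_\pm=\frac cG+\frac{G^{3/4}}{|\tau\pm ib|}.$$
The table gives $\rho_\pm\le\frac12c_0m^{\pm1}$ and
$$v\lesssim G^{-1/4}\rho_0,\quad \frac vd\lesssim g\rho_0,\quad vm^{\pm1}\lesssim g\rho_\pm,\quad
a_1:=\kappa\rho_0+\frac{\rho_0+\rho_+\rho_-}G\lesssim G^{-5/4}.\tag{4.3}$$

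Replace $(r,p)$ by coordinates $(\tau,\nu)$, defined by
$$r=r_0(\tau)e^{4\nu},\qquad p=p_0(\tau)e^{-3\nu}.$$
Use the frame in which $y$ has polar angle $f_0(\tau)$, so that $y_\pm=rq^{\pm1}$. At $\tau=0$ this is the pericentre frame.

Suppose that $|\operatorname{Im}\lambda+\log m|\le2$, $|z|\le c_0m$ and $|\bar z|\le c_0/m$, and that $I,\nu$ are small. By (2.2), $x_\pm=O(m^{\pm1})$ and $x_3=O(1)$. Thus $x_\pm/y_\pm$ and $x_3/r$ are $O(\varrho/d+1/|r_0|)$. Since
$$|y-\mu x|^2=r^2\big[(1-\mu x_+/y_+)(1-\mu x_-/y_-)+\mu^2x_3^2/r^2\big],\tag{4.4}$$
$V$ is holomorphic there and $V=O(v)$. Let $V_f$ denote the derivative in the polar angle of $y$. Cauchy estimates show that $V_I$, $rV_r$, $V_f$, $mV_z$ and $m^{-1}V_{\bar z}$ are all $O(v)$.

Now restrict to
$$|\operatorname{Im}\lambda+\log m|\le1,\qquad |E|\le\rho_0,\qquad |z|\le\rho_+,\qquad |\bar z|\le\rho_-.\tag{4.5}$$
The definition of $E$ reads
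$$2Er_0^2/G^2=\sigma^2e^{-6\nu}+(\Gamma/G)^2e^{-8\nu}-(1+\sigma^2)e^{-4\nu}.$$
At $\nu=0$, $\Gamma=G$, the right side vanishes and has $\nu$-derivative $-2(2+\sigma^2)$. So this equation and (2.1) determine $\nu=O(a_1)$ and $I=O(\rho_0)$ holomorphically. Differentiating $pr^{3/4}=p_0r_0^{3/4}$ along the flow gives
$$\dot\tau=\frac{e^{-9\nu}}{2+\sigma^2}\Big(\frac{4\Gamma^2}{G^2}-2(1+\sigma^2)e^{4\nu}+3\sigma^2e^{2\nu}-\frac{4r^3V_r}{G^2}\Big)=1+O(a_1).$$
Put $\beta=\Gamma/r^2-\dot\tau G/r_0^2=O(g/G)$. The remaining equations are
$$\dot E=-pV_r-\Gamma r^{-2}V_f,\qquad \dot z=-iV_{\bar z}-i\beta z,\qquad \dot\lambda=h'(I)+V_I-\beta,$$
together with the conjugate equation for $\bar z$. Write $w=(w_0,w_+,w_-)=(E,z,\bar z)$. By (4.3), on the domain (4.5) the system has the form
$$\frac{dw_j}{d\tau}=F_j=O(g\rho_j),\qquad \frac{d\lambda}{d\tau}=1+a,\qquad a=O(G^{-1/4}).\tag{4.6}$$

Let $a^0(\tau,z\cdot\bar z)$ be the expression obtained from $a$ by setting $E=I=V=0$. Then, with $C$ independent of $c$,
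$$|a^0|\le C|z\cdot\bar z|/G,\qquad a-a^0=O((1+\kappa)\rho_0).\tag{4.7}$$
On $\Sigma^0$ the last bound is $O(g)$.

### Step 2. The parabolic orbits as graphs

For $u=\sum u_k(\tau)e^{ik\lambda}$ and a positive weight $\rho(\tau)$, let
$$\|u\|_\rho=\sum_ke^{|k|/2}\sup_\tau\frac{m^k|u_k|}{\rho}.$$
Then $\|uu'\|_{\rho\rho'}\le\|u\|_\rho\|u'\|_{\rho'}$. Expanding in Fourier and Taylor series shows the following. If a holomorphic function is $O(\rho)$ on (4.5), then substitution into it is bounded and Lipschitz from the ball $\max_j\|w_j\|_{\rho_j}\le\frac12$ to the norm $\|\cdot\|_\rho$.

A graph $w(\lambda,\tau)$ is invariant when
$$(\partial_\tau+\partial_\lambda)w=R:=F(w)-a(w)\partial_\lambda w.\tag{4.8}$$
On $\Sigma^\pm$, invert the left side by
$$(\mathcal GR)_k(\tau)=\int_\infty^\tau e^{ik(\tau'-\tau)}R_k(\tau')\,d\tau'.$$
The path is the ray in $\Sigma^\pm$ that leaves $\tau$ upward at $45^\circ$ if $k>0$, downward at $45^\circ$ if $k<0$, and horizontally if $k=0$.

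The function $\log m$ is $O(1/G)$-Lipschitz, because $m$ is locally constant unless $d\gtrsim G$. The weights $g,\rho_j$ change between $\tau$ and $\tau'$ by a factor at most $C(1+|\tau-\tau'|)^2$. Along horizontal rays $\rho_j$ decreases and $\int g=O(G^{-1/4}\log G)$. Hence
$$\|\partial_\lambda\mathcal GR\|_{g\rho_j}\lesssim\|R\|_{g\rho_j},\qquad \|\mathcal GR\|_{\rho_j}\lesssim G^{-1/4}\log G\,\|R\|_{g\rho_j}.$$

Fix a *label* $w^\infty=(0,z,\bar z)$ with $|z|\le c/(4G)$, and put $w=w^\infty+\mathcal GR$. By (4.6), equation (4.8) becomes a contraction for $R$ on a ball of bounded radius. We obtain invariant graphs $w^\pm$ over $\Sigma^\pm$, holomorphic in the label, with
$$\|w_j^\pm-w_j^\infty\|_{\rho_j}\lesssim G^{-1/4}\log G,\qquad \|\partial_\lambda w^\pm_j\|_{g\rho_j}\lesssim1.\tag{4.9}$$

For real data these graphs consist of real orbits. Along them $Er$ is small, $w\to w^\infty$, and both $f_0$ and the osculating true anomaly tend to $\pm\pi$. By the uniqueness in Lemma 2, $w^\pm(\cdot,0)$ describes the circle $j^\pm(\cdot,z)$. This identity extends to complex labels by analyticity.

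### Step 3. The difference of the graphs

Give $w^+$ the label $z$. Give $w^-$ the label $z^{\rm in}=z+O(G^{-3})$ for which $\Delta=w^--w^+$ satisfies $\langle\Delta z\rangle=0$ at $\tau=0$. This label exists and is holomorphic in $z$ by Lemma 2.

At $\tau=0$, equations (3.3) and (2.1) give
$$\langle\Delta I\rangle=\tfrac12\big\langle\omega(\partial_\lambda z^++\partial_\lambda z^-,\Delta z)\big\rangle,\qquad
\Delta I=-(1+o(1))\Delta E+O(G^{-6})|\Delta z|.\tag{4.10}$$
There $G^{-6}\rho_\pm/\rho_0=o(1)$. By Lemma 3, it follows that
$$|\langle\Delta E\rangle|/\rho_0\le o(1)\max_j\sup_\lambda|\Delta_j|/\rho_j\qquad\text{at }\tau=0.\tag{4.11}$$

On $\Sigma^0$, write $\tau=is$ and define
$$\gamma(s)=G^{1/2}e^{-d}\,m(i|s|)/\rho_0 .$$
We claim that, with norms taken over $\Sigma^0$,
$$\mathcal N:=\max_j\big(\|\Delta_j\|_{\gamma\rho_j}+\|\partial_\lambda\Delta_j\|_{\gamma\rho_j}\big)=O(1).\tag{4.12}$$
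This quantity is finite because $\Sigma^0$ is compact.

Put $g_1=G^{-1/5}/d$, so that $\sup g_1+\int g_1\,ds=o(1)$. Evaluate $a^0$ at the label; then $|a^0|\le Cc^2G^{-3}$. On $\Sigma^0$ we have $\rho_+\rho_-/G\lesssim1/d$, so (4.7) and (4.9) give $\|a(w^+)-a^0\|_{g_1}\lesssim1$. Subtracting the two equations (4.8) therefore gives, for the Fourier coefficients,
$$\frac{d\Delta_{j,k}}{ds}=k\Delta_{j,k}+ka^0\Delta_{j,k}+Q_{j,k},\qquad \|Q_j\|_{g_1\gamma\rho_j}\lesssim\mathcal N.\tag{4.13}$$
Treat the last two terms as forcing. Integrate from $s=b-1$ if $k>0$, from $s=1-b$ if $k<0$, and from $s=0$ if $k=0$.

Let $M(s)=e^sm(is)$. Its logarithmic derivative is at least $\frac12$, and $M(-s)=1/M(s)$. The ratio $\gamma\rho_j/M$ is a constant multiple of
$$\frac{M(|s|)}{M(s)}\cdot\frac{\rho_j}{\rho_0}.$$
This is nonincreasing in $s$, up to a factor independent of $c$. For $s\ge0$ the reason is that $\rho_j/\rho_0$ increases with $d$. For $s\le0$ the exponential factor dominates.

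So for $k\ge1$ the kernel acting on $m^k\Delta_{j,k}/(\gamma\rho_j)$ is at most $Ce^{-(k-1)|s-s'|/2}$. The case $k\le-1$ is symmetric. For $k=0$ the kernel is bounded, because $\gamma\rho_j$ increases with $|s|$ up to a constant factor.

For $|k|\le1$ we use $\int|a^0|\,ds\le Cc^2$ and $\int g_1\,ds=o(1)$. For $|k|\ge2$ we use $\sup(|a^0|+g_1)=o(1)$, and the kernel gains a factor $1/|k|$. The boundary terms with $k\neq0$ are $O(1)$ by (4.9), since $\gamma\asymp g$ at the endpoints. The boundary terms with $k=0$ are $o(1)\mathcal N$ by (4.11). Altogether,
$$\mathcal N\le O(1)+(Cc^2+o(1))\mathcal N.$$
This proves (4.12) if $c$ is small.

### Step 4. The first harmonic

Let $\tau_1=i(b-1)$, and let $\Delta E_1$ be the coefficient of $e^{i\lambda}$ in $\Delta E$. By construction, $\Delta E_1(\tau_1)$ is the integral of $e^{i(\tau-\tau_1)}R_{0,1}$ along the two upward rays at $\tau_1$, traversed from left to right. In the variable $u=b+i\tau$ this is a Hankel contour through $u=1$. The integrand is $O(G^{1/2}|e^u|)$, and the term $a\,\partial_\lambda E$ contributes $o(G^{1/2})$.

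For bounded $u$ we have $Gy_+\to u$ and $y_-/G^2\to2$, while $x_-/y_-$ and $x_3/r$ tend to $0$. Put $e^{i\hat\lambda}=Ge^{i\lambda}$. By (2.2) and (4.9), $Gx_+=x_\infty(\hat\lambda,Gz)+o(1)$. Then (4.4) gives $G^{1/2}V=\mathcal V+o(1)$, where
$$\mathcal V=-\frac1{\sqrt2}\sum_{n\ge2}c_n4^{-n}\binom{2n}n x_\infty^n\,u^{-n-1/2}.$$
Likewise, the equation for $\dot E$ gives $G^{1/2}F_0=-\partial_\tau\mathcal V+o(1)$.

Apply dominated convergence, integrate by parts, and use Hankel's formula
$$4^{-n}\binom{2n}n\int e^uu^{-n-1/2}\,du=\frac{2i\sqrt\pi}{n!}.$$
The coefficient of $e^{i\lambda}$ in $x_\infty(\hat\lambda,Gz)^n$ is $G\Phi_n(Gz)$, so
$$\Delta E_1(\tau_1)=-ie^{-1}G^{1/2}\big(\Phi(Gz)+o(1)\big).$$

For $s\ge0$, (4.12) gives $Q_{0,1}=O(g_1G^{1/2}e^{-d})$. Solving (4.13) down to $s=0$ yields
$$\Delta E_1(0)=-i\varepsilon G^{1/2}\big(\chi\,\Phi(Gz)+o(1)\big),\qquad \chi=\exp\Big(-\int_0^{b-1}a^0\,ds\Big).\tag{4.14}$$

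### Step 5. The other harmonics

Restrict to $|s|\le b/2$. There $m\asymp1$ and $\Delta=O^*(\varepsilon e^{|s|})$. Use $I$ instead of $E$ as a coordinate, write the graphs as $(I^\pm,z^\pm)(\lambda,\tau)$, and let $a=a(w^+)$.

The flow preserves $\Omega$, since $dp\wedge dr$ vanishes on the sections $\tau=\text{const}$. The coordinates
$$\lambda,\qquad \varphi=I-I^+-\omega(\partial_\lambda z^+,z-z^+),\qquad z-z^+$$
are symplectic, and the invariant graph $w^+$ is given by $\varphi=z-z^+=0$. Up to a function of $\tau$, the Hamiltonian is therefore $(1+a)\varphi$ plus terms quadratic in $(\varphi,z-z^+)$. Their coefficients are $O^*(1)$ by Cauchy estimates. Hence the restriction of $\varphi$ to the graph $w^-$ satisfies
$$\partial_\tau\varphi+\partial_\lambda\big((1+a)\varphi\big)=O^*(\varepsilon^2e^{2|s|}).\tag{4.15}$$

Next solve $(\partial_\tau+\partial_\lambda)U=-a-a\,\partial_\lambda U$. Integrate the positive modes from $s=b/2$, the negative modes from $s=-b/2$, and the mean from $s=0$. Since $\|a\|_1\le(Cc^2+o(1))G^{-3}$, this is a contraction. It gives $U=O(c^2)$ and $\partial_\lambda U=o(1)$, and $U=o(1)$ at $s=0$.

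Put $\psi=\lambda+U$. Then $\partial_\lambda\psi$ solves the homogeneous form of (4.15). So $\hat\varphi=\varphi/\partial_\lambda\psi$, as a function of $(\psi,\tau)$, satisfies
$$(\partial_\tau+\partial_\psi)\hat\varphi=O^*(\varepsilon^2e^{2|s|})\qquad\text{on }|\operatorname{Im}\psi+\log m|\le\tfrac14.$$
For $k\ge2$, integrating from $s=b/2$ gives
$$|\hat\varphi_k(0)|\le O^*(e^{-k/4})\Big(\varepsilon e^{b/2}M(b/2)^{-k}+\int_0^{b/2}\varepsilon^2e^{2s}M(s)^{-k}ds\Big)=O^*(e^{-k/4}\varepsilon^{3/2}).$$
The case $k\le-2$ is symmetric, and $\hat\varphi_0(0)=\langle\varphi\rangle=O^*(\varepsilon^2)$ by (4.10).

Set $W_{\pm1}=\mp i\hat\varphi_{\pm1}(0)$. At $\tau=0$ we then have $\varphi=\partial_\lambda W+O^*(\varepsilon^{3/2})$. Moreover $\varphi=-\Delta E+o(\varepsilon G^{1/2})$, by (4.10) and (4.12). So (4.14) gives (4.2).

It remains to prove (4.1). We have $Z(\lambda,z^{\rm in})=z+O^*(\varepsilon)$. By (3.3), the circle $j^+(\cdot,z)$ is a characteristic of the hypersurface parametrized by $j^+$. The tangent space of that hypersurface along the circle is thus $\{d\varphi=0\}$. Consequently
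$$\mathcal D(\lambda,z^{\rm in})=\varphi+O^*(\varepsilon^2)=\partial_\lambda W(\lambda,z)+O^*(\varepsilon^{3/2}).$$

Equations (3.3) and (3.4) also give $\omega=Z^*\omega+d\mathcal D\wedge d\lambda$ on $(\lambda,z)$-space. This says that each $Z(\lambda,\cdot)$ is symplectic, and that $\partial_\lambda Z$ is the Hamiltonian vector field of $\mathcal D(\lambda,\cdot)\circ Z(\lambda,\cdot)^{-1}$, evaluated at $Z$. That Hamiltonian equals $\partial_\lambda W+O^*(\varepsilon^{3/2})$. Let $S$ be $Z(0,\cdot)$ followed by the time-one map of $-\mathcal X_{W(0,\cdot)}$. Integrating in $\lambda$ gives (4.1), and Proposition 4 is proved. $\square$

## 5. Steering the binary

Fix $0<\delta<1/20$. From now on, constants may depend on $\delta$.

### A nearly invariant torus

By Lemma 3 and (4.1), in the variable $Gz$ the map $S$ is the rotation by $\alpha$, plus a constant $O(G^{-4})$, plus a holomorphic term $O(G^{-5})$. It therefore has a real fixed point of size $O(1/G)$. By (3.5), the eigenvalues at this point are simple, and so by symplecticity they lie on the unit circle.

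Diagonalize, and apply the Birkhoff normal form up to a fixed order greater than $3/\delta$. At each step, terms of size $O(G^{-5})$ are divided by divisors $\gtrsim G^{-4}$, and the map remains $O(G^{-5})$-close to the rotation. We obtain a real symplectic change $Gz=u+O(1/G)$ on a fixed polydisc such that, for $|u|\lesssim\varepsilon^\delta$,
$$(Su)_j=u_je^{i\alpha_j(Y)}+O(\varepsilon^2),\qquad Y=(|u_1|^2,|u_2|^2).\tag{5.1}$$
The $\alpha_j(Y)$ are real polynomials with bounded coefficients, and $\alpha_j(0)=\alpha_j+O(G^{-5})$.

Let $A=W_1/(\varepsilon G^{1/2})$. By (4.2), $A=\chi(u\cdot\bar u)\Phi(u)+o(1)$ on a fixed complex polydisc, so the same holds for each Taylor coefficient. Write $\Phi=C_1u_1+\cdots$. The terms of $|\chi\Phi|^2$ of degree one in $\bar u$ are $\bar C_1\bar u_1\Phi(u)$. On the small torus $u_j=\eta e^{i\phi_j}$, Lemma 1 therefore gives two facts:

- $|A-A(0)|=(|C_1|+o(1))\eta$;
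- the coefficient of $e^{2i\phi_j}$ in $|A|^2$ is $B_j\eta^2+B_j'\eta^4+O(\eta^6)$, with $|B'_j|\gtrsim1$.

Choose $\eta\in\{1,4,16,64\}\cdot\varepsilon^\delta$ differing by a factor at least $2$ from each of the three numbers $|A(0)/C_1|$, $|B_1/B_1'|^{1/2}$ and $|B_2/B_2'|^{1/2}$. On this torus,
$$|A|\gtrsim\eta,\qquad\text{and the coefficients of }e^{2i\phi_1},e^{2i\phi_2}\text{ in }|A|^2\text{ have modulus}\gtrsim\eta^4.\tag{5.2}$$
This choice requires no lower bound on $|A(0)|$, which is why no condition on the masses arises.

Put
$$Y^0=(\eta^2,\eta^2),\qquad \mathcal U=\{|Y-Y^0|\le3\eta^8\},\qquad E_*=\varepsilon\eta^7,\qquad \mathcal X=\mathcal X_{2|W_1|}.$$
For $E<0$ we also use the period $P=2t_*(E)$ as a variable.

### Two passages

An orbit with data $(E,z)$ at one apocentre and $(E',z')$ at the next has phase $\lambda$ at the pericentre between them precisely when
$$(I^-,z^-)(\lambda,E,z)=(I^+,z^+)(\lambda,E',z').\tag{5.3}$$

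**Lemma 5.** *For $E,E'\in[-E_*,0)$, $z\in\mathcal U$ and each sign $\varsigma=\pm1$, equation (5.3) has a solution $(\lambda,z')$, of class $C^1$ in $(z,P,P')$, with*
$$z'=Sz+\varsigma\mathcal X(Sz)+O^*(\varepsilon\eta^6),\tag{5.4}$$
$$|\partial_zz'|\le2,\qquad \partial_z\lambda=O^*(1/\eta),\qquad |\partial_{P,P'}z'|\le\varepsilon^2,\qquad |\partial_{P,P'}\lambda|\le\varepsilon.\tag{5.5}$$
*If instead $z'\in\mathcal U$ is given, one can solve for $(\lambda,z)$, with (5.4) and the corresponding bounds (5.5).*

*Proof.* Define $Z$ and $\mathcal D$ as in (3.4), with $E,E'$ in place of $0$. Then (5.3) means $z'=Z$ and $\mathcal D=0$. By Lemma 2, these functions differ from their values at $E=E'=0$ by $O^*(E_*)$ on the complex domain. So (4.1) holds for them with error $O^*(E_*)$, also after differentiation in $(\lambda,z)$.

By (5.2), $W(\cdot,Sz)=2|W_1|\cos(\psi+\arg W_1)$ has amplitude $\gtrsim\varepsilon\eta$. Hence $\mathcal D$ has exactly two zeros. They lie within $O^*(\eta^6)$ of the maximum and the minimum of $W$, and $|\partial_\lambda\mathcal D|\gtrsim\varepsilon\eta$ at both. At these extrema, $\partial_zW=\pm\partial_z(2|W_1|)$. This gives (5.4).

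The bounds (5.5) follow by implicit differentiation from
$$\partial_\lambda Z,\ \partial_z\mathcal D=O^*(\varepsilon),\qquad \partial_zZ=\mathrm{Id}+o(1),\qquad \partial_{P,P'}(Z,\mathcal D)=O^*(E_*^{5/2}).$$
For the last assertion, invert $Z$ in $z$ and repeat the argument. $\square$

**Lemma 6.** *There is a rule $z\mapsto\varsigma(z)$ with the following property. Suppose that $|Y(z_0)-Y^0|\le\eta^8$ and that, uniformly in $n$ and as long as $z_n\in\mathcal U$,*
$$z_{n+1}=Sz_n+\varsigma(z_n)\mathcal X(Sz_n)+O^*(\varepsilon\eta^6).$$
*Then $|Y(z_n)-Y^0|\le2\eta^8$ for all $n\ge0$. There is a similar rule for backward sequences.*

*Proof.* Let $y_n=Y(z_n)-Y^0$ and $v_n=(dY\cdot\mathcal X)(Sz_n)=O^*(\varepsilon)$. By (5.1),
$$y_{n+1}=y_n+\varsigma v_n+O^*(\varepsilon\eta^6).$$
Choose $\varsigma$ so that $\varsigma\,y_n\cdot v_n\le0$. Then
$$|y_{n+1}|^2\le|y_n|^2-2|y_n\cdot v_n|+O^*(\varepsilon^2+\varepsilon\eta^6|y_n|).\tag{5.6}$$

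Suppose that $\eta^8\le|y_n|\le\frac32\eta^8$, and let $e=y_n/|y_n|$. The 41 points $Sz_{n+l}$, $0\le l\le40$, lie within $O(\eta^7)$, in the coordinate $u$, of torus points with angles $\phi+l\alpha(Y^0)$. Since $\mathcal X$ is Hamiltonian, $|e\cdot v_{n+l}|\gtrsim\varepsilon|f|$ at these points, where $f=e\cdot\nabla_\phi|A|^2$.

On the torus, $f$ is a trigonometric polynomial in the 41 harmonics with $|k_1|+|k_2|\le4$, up to an error $O(\eta^5)$. By (5.2), one of its coefficients has modulus $\gtrsim\eta^4$. By (3.5), the numbers $e^{ik\cdot\alpha(Y^0)}$ are at mutual distance $\gtrsim G^{-4}$, so their Vandermonde matrix has inverse $O^*(1)$. It follows that
$$|e\cdot v_{n+l}|\ge G^{-C}\varepsilon\eta^4\qquad\text{for some }l\le40.$$

Summing (5.6) over these steps gives
$$|y_{n+41}|^2\le|y_n|^2-G^{-C}\varepsilon\eta^{12}+O^*(\varepsilon^2+\varepsilon\eta^{14})<|y_n|^2.$$
Each step changes $y_n$ by $O^*(\varepsilon)$. By induction over blocks of 41 steps, $|y_n|\le\eta^8+O^*(\varepsilon)$ for all $n$.

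For backward sequences, apply the same argument to $z=S^{-1}(z'-\varsigma\mathcal X(z'))+O^*(\varepsilon\eta^6)$. $\square$

## 6. Orbits with prescribed return times

Let $P_*=2\pi(2E_*)^{-3/2}$.

**Proposition 7.** *Let $|Y(z_0)-Y^0|<\eta^8$, and let $(p_n)_{n\in\mathbb Z}$ be any sequence with $p_n\ge2P_*$. There is a collision-free orbit, defined for all time, whose successive apocentres have data $(E_n,z_n)$ with the given $z_0$, with $z_n\in\mathcal U$, and with $|P_n-p_n|\le5$.*

*Proof.* Let $\lambda_j$ be the phase at the pericentre preceding apocentre $j$. Given $z_0$, the periods and the signs, Lemma 5 determines the $z_j$ and $\lambda_j$ successively in both directions. The half-orbits join at apocentre $j$ exactly when
$$P_j+\Psi_j\in2\pi\mathbb Z,\qquad \Psi_j=\lambda_j+\Theta^+(\lambda_j,E_j,z_j)-\lambda_{j+1}-\Theta^-(\lambda_{j+1},E_j,z_j).\tag{6.1}$$

We solve these equations in stages. At stage $n$ we have periods $P_j$ for $|j|\le n$, with $P_{\pm n}=p_{\pm n}$. We also have signs for the passages between them, and (6.1) holds for $|j|<n$. Let $z^\flat_{\pm n}$ be the values of $z_{\pm n}$ at this stage. Stage $0$ consists of $P_0=p_0$.

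To pass to stage $n+1$, choose the two new signs by applying the rules of Lemma 6 to $z^\flat_{\pm n}$, and set $P_{\pm(n+1)}=p_{\pm(n+1)}$. Let the periods with $|j|\le n$ vary in the ball of radius $4$ about their current values, for the norm
$$\|\Delta P\|=\max_j8^{\,n-|j|}|\Delta P_j|.$$
By (5.5), Lemma 2 and induction on $|j|$,
$$|\Delta z_j|\lesssim\varepsilon^2\,8^{|j|-n}\|\Delta P\|,\qquad |\Delta\Psi_j|\lesssim\varepsilon\,8^{|j|-n}\|\Delta P\|,\tag{6.2}$$
with constants independent of $n$.

On this ball, choose real lifts of the $\Psi_j$ so that, at the centre, $P_j+\Psi_j$ vanishes for $|j|<n$ and lies in $[-\pi,\pi]$ for $|j|=n$. The map $P\mapsto-\Psi(P)$ moves the centre by at most $\pi$ and has Lipschitz constant $O(\varepsilon)$. It therefore has a fixed point in the ball, which defines stage $n+1$.

By (6.2), each $z_j$ stays within $O(\varepsilon^2)$ of $z_j^\flat$ at all later stages, and throughout the balls used. So the sequence $z^\flat_j$ satisfies the hypothesis of Lemma 6 in each direction. Inductively, every point used lies in $\mathcal U$, and the construction continues forever.

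Each $P_j$ moves in total by at most $4\sum_{k\ge0}8^{-k}<5$. The limiting sequence satisfies (5.3) and (6.1) for all $j$, and so defines an orbit. Along it $|x|\asymp1$ and $r\gtrsim G^2$, and physical time is comparable to Kepler time. $\square$

On this orbit $r\asymp G^2$ at every pericentre and $r\asymp p_n^{2/3}$ at apocentre $n$. In each time direction, the orbit is therefore bounded if $(p_n)$ is bounded, and oscillatory otherwise.

## 7. Proof of the Theorem

We use the slicing inequality [Ma, Theorem 7.7]. For any subset $\mathcal A$ of Euclidean space and any Lipschitz map $f:\mathcal A\to\mathbb R^k$,
$$\int^*\mathcal H^s\big(\mathcal A\cap f^{-1}(y)\big)\,dy\le C\,\mathcal H^{s+k}(\mathcal A).$$
Thus, if all fibres over an open set have dimension at least $s$, then $\dim\mathcal A\ge s+k$. No measurability is required.

### The Lipschitz constant of a return

Call a period *ordinary* if it lies in $[P_*,4P_*]$. Represent the pericentre following apocentre $n$ by $\mathbf x_n=(\lambda_{n+1},E_n,z_n)$. For ordinary periods these are $C^1$ coordinates on the pericentre section, by Lemma 2. For two orbits from Proposition 7, put
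$$d_n=|\Delta\lambda_{n+1}|+\varepsilon^{-1}\big(|\Delta E_n|+|\Delta z_n|\big),$$
where phases are compared on the circle.

For ordinary periods, consider the functions $Z,\mathcal D$ from the proof of Lemma 5. Their $\lambda$-derivatives are $O^*(\varepsilon)$, their other first derivatives are $O^*(1)$, and $\partial_{E'}\mathcal D=1+o(1)$ by Lemma 2. These bounds hold for all $\lambda$ and on a ball in $z$ containing $\mathcal U$. Therefore, whichever signs the two orbits use,
$$|\Delta E_{n+1}|+|\Delta z_{n+1}|\le O^*(1)\big(\varepsilon|\Delta\lambda_{n+1}|+|\Delta E_n|+|\Delta z_n|\big).$$
The same holds with $(E_n,z_n)$ and $(E_{n+1},z_{n+1})$ exchanged. From (6.1) and Lemma 2,
$$|\Delta\lambda_{n+1}|\lesssim|\Delta\lambda_n|+E_*^{-5/2}|\Delta E_n|+|\Delta z_n|,$$
and the same holds with $\lambda_n$ and $\lambda_{n+1}$ exchanged. Hence, between ordinary periods,
$$d_{n\pm1}\le Kd_n,\qquad K=G^C\varepsilon E_*^{-5/2}.\tag{7.1}$$

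If the periods involved lie in $[P_*,jP_*+5]$, then (7.1) holds with some finite constant $K_j$. Indeed, the data lie in a compact set. The maps $\mathbf x_n\mapsto\mathbf x_{n\pm1}$ are locally Lipschitz, being compositions of the parametrizations in Lemma 2 with the flow between transverse sections.

### Bounded and oscillatory ends

Let $\mathcal P=20\mathbb Z\cap[2P_*,3P_*]$ and $N=\#\mathcal P\asymp E_*^{-3/2}$. Since $E_*\asymp\varepsilon^{1+7\delta}$,
$$\lim_{G\to\infty}\frac{\log N}{\log K}=\frac{3+21\delta}{3+35\delta}>1-5\delta.\tag{7.2}$$

Fix a large $G$. Choose positive integers $n_4<n_5<\cdots$ so sparse that
$$\sum_{n_j\le n+1}\log(2+K_j)=o(n).$$
In each time direction that is to be oscillatory, prescribe $p_{\pm n_j}=jP_*$. Let all other $p_n$ range freely over $\mathcal P$, and give the set of these sequences the uniform product measure.

Fix $z_0$. Proposition 7 assigns to each sequence a point $\mathbf x_0$ of $\mathcal C_1^-\cap\mathcal C_2^+$ in the two-dimensional slice $\{z=z_0\}$.

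Suppose that two sequences differ at an index $j$ with $|j|\le n$. Then $|\Delta P_j|\ge10$, so $d_j$ is bounded below by a positive constant depending only on $G$. By (7.1),
$$d_0\ge K^{-n-o(n)}.$$
A set of smaller diameter thus contains only points from one cylinder over $[-n,n]$, and such a cylinder has measure $N^{-2n+o(n)}$. Summing over any cover shows that the slice contains a subset of $\mathcal C_1^-\cap\mathcal C_2^+$ of dimension at least
$$\frac{2\log N}{\log K}>2-10\delta.$$

This holds for an open set of $z_0$. By slicing, $\mathcal C_1^-\cap\mathcal C_2^+$ has codimension at most $10\delta$ in the pericentre section.

### A hyperbolic end

By time reversal we may take $\mathcal C_1=HE$. For $0<E\le E_*$, define
$$I^-(\lambda,E,z)=I^-(\lambda,0,z)-E,\qquad z^-(\lambda,E,z)=z^-(\lambda,0,z).$$
We claim that these points of the section belong to $HE^-$.

The image of $j^-$ is a graph of $I$ over the other coordinates, and the new points lie below it. The points of Lemma 2 with $E<0$ never meet this graph. They lie above it when $E=-G^{-3}$, and hence for all $E<0$.

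Follow a new point backward. While (3.1) applies, the outer energy is $O(G^{-6})$ and $z$ changes by $O(G^{-3})$. By uniqueness in Lemma 2, the orbit can neither reach an apocentre nor stay in the domain of (3.1) forever. So it reaches a point where the outer energy equals $c_0T^{-2/3}\asymp1/r$, and there $r\gtrsim G^6$. From then on $|dE/dr|=O(r^{-4})$. The outer energy therefore stays bounded below by a positive number, $r$ grows linearly, and the total perturbation of the binary, $O(\int r^{-3})$, is small. This proves the claim.

Now fix $E_0\in(0,E_*)$ and $z_0$. The proof of Lemma 5 applies to a first passage with these incoming data. The proof of Proposition 7 then applies with unknowns $P_n$, $n\ge1$, and equations (6.1) for $j\ge1$.

The counting argument, in the forward direction only, gives a set of phases $\lambda_1$ of dimension at least $\log N/\log K>1-5\delta$. Slicing over $(E_0,z_0)$ shows that $HE^-\cap\mathcal C_2^+$ has codimension at most $5\delta$ in the section.

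### Conclusion

The section has dimension $4$ in the planar problem and $6$ in the spatial one. The set $\mathcal C_1^-\cap\mathcal C_2^+$ is invariant under the flow, which adds one dimension. It is also invariant under rotations, which act freely and add one or three dimensions.

So for every $G\ge G_0(\delta)$, this set has dimension at least $D-2-10\delta$ in the level set of $(H,J)$. Renaming $\delta$ gives part 1.

Slicing over $J$, and over $(H,J)$, gives dimension at least $D-1-10\delta$ in each negative energy level and at least $D-10\delta$ in phase space. Since $\delta$ is arbitrary, part 2 follows. $\blacksquare$
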